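\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\m}[1]{\mathsf{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\ip}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}

\title{Universality Laws for High-Dimensional Learning with Trained Features}
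\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Gaussian equivalence for two-layer networks whose features are trained. The width is proportional to the input dimension, the sample size is proportional to the number of weights, and each step moves the neurons by a distance of order one. We show that any fixed number of steps of full-batch spherical gradient descent is asymptotically equivalent to an explicit recursion on Gaussian matrices that involves no data. This gives the exact limits of the training and generalization errors, for smooth and possibly non-convex losses and for smooth activations with no affine component. The main step, valid for arbitrary adaptive first-order algorithms, compares the density of everything the algorithm observes with its density under Gaussian data. It rests on a central limit theorem that survives exponential changes of measure.
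\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

Suppose that we are given $n$ labeled examples $(x_i,y_i)$, with $x_i\in\R^d$, and that we fit them by a two-layer network
\[
f_W(x)=\frac1{\sqrt k}\sum_{j=1}^k\sigma(w_j\cdot x),
\]
where $W\in\R^{k\times d}$ has unit rows $w_j$. The labels are $y_i=\theta(f^*(x_i),\varepsilon_i)$. Here $\varepsilon_i$ is noise and $f^*$ is a teacher network of the same form, with width $k_*$, weights $W^*$ and activation $\sigma_*$.

If $W$ is frozen at a random value and only an output layer is fitted, one obtains the random feature model. Hu and Lu \cite{HuLu} proved that, for $n\asymp k\asymp d$, its errors do not change when the features are replaced by Gaussian vectors with matching covariance. Much of the interest in that model comes from its role as a stand-in for a network whose features are learned. In this paper we study such a network directly.

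We train $W$ by gradient descent on $\frac kn\sum_i\ell(f_W(x_i),y_i)$, keeping each row on the unit sphere. The inputs are used through two operations, the \emph{forward pass} and the \emph{backward pass}:
\begin{equation}\label{eq:passes}
F(W)=\big(f_W(x_i)\big)_{i\le n},\qquad
D(W,r)=\frac{\sqrt k}{n}\,P_W\Big(\sum_{i=1}^n r_i\,\sigma'(Wx_i)\,x_i^\top\Big).
\end{equation}
The map $P_W$ projects the $j$th row of a matrix onto $w_j^\perp$, and scalar functions act entrywise. We write $F^*=(f^*(x_i))_{i\le n}$ and $\psi(u,u^*,\varepsilon)=\partial_u\ell(u,\theta(u^*,\varepsilon))$. The iteration is
\begin{equation}\label{eq:gd}
F^t=F(W^t),\quad r^t=\psi(F^t,F^*,\varepsilon),\quad D^t=D(W^t,r^t),\quad W^{t+1}=\mathcal R(W^t-\eta D^t),
\end{equation}
where $\mathcal R$ rescales each row to unit length. For a performance measure $\chi$, the \emph{training error} and the \emph{generalization error} are
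\[
\mathcal E^t_{\rm train}=\frac1n\sum_{i=1}^n\chi(F^t_i,F^*_i,\varepsilon_i),\qquad
\mathcal E^t_{\rm gen}=\E_{x,\varepsilon}\,\chi\big(f_{W^t}(x),f^*(x),\varepsilon\big),
\]
with the expectation taken over a new example.

We work in the regime $k\asymp d$ and $n\asymp kd$, where there are about as many weights as examples. The network then learns features and overfits at the same time. It cannot be linearized at initialization, and the empirical risk cannot be replaced by its mean.

\subsection{The Gaussian Equivalence Conjecture for Trained Features}

Let $\mathcal G_1,\dots,\mathcal G_n$ be independent centered Gaussian processes indexed by $L^2(\mathcal N(0,I_d))$, with $\E\,\mathcal G_i(g)\mathcal G_i(g')=\E\, g(x)g'(x)$. The \emph{Gaussian model} replaces $g(x_i)$ by $\mathcal G_i(g)$ for each of the functions $g$ that appear in $F^*$ and in \eqref{eq:passes}. The conjecture is that training cannot detect this replacement. Versions of it are the starting point of the non-rigorous dynamical theories in \cite{MU,MBB}.

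Let $\mu_m$ and $\mu_m^*$ be the coefficients of $\sigma$ and $\sigma_*$ in the orthonormal Hermite basis. We will assume that they vanish for $m=0,1$. Put
\[
\xi(q)=\sum_{m\ge3}\mu_m^2q^m,\qquad \xi_*(q)=\sum_{m\ge3}(\mu^*_m)^2q^m .
\]
In the Gaussian model, $\sigma(w\cdot x_i)$ becomes $\mu_2w^\top G_iw+U_i(w)$. Here $G_i$ is a symmetric matrix, standard Gaussian for the Frobenius inner product, and $U_i$ is an independent Gaussian field with covariance $\xi(w\cdot w')$. The backward pass becomes
\begin{equation}\label{eq:MA}
D(W,r)=P_W(2\mu_2WM+A),\qquad M=\frac{\sqrt k}n\sum_ir_iG_i,\qquad A_j=\frac{\sqrt k}n\sum_ir_i\nabla U_i(w_j),
\end{equation}
where $A_j$ is the $j$th row of $A$ and the gradient is taken in mean square.

For a fixed $W$, a central limit theorem relates the two models. The difficulty is that $W^t$ has about $n$ degrees of freedom, all fitted to the same data. Moreover, each example contributes a gradient with $kd$ entries that is built from only $d$ random numbers.

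\subsection{Main Contributions}

We prove a form of this conjecture and solve the resulting dynamics, under the following assumptions.
\begin{enumerate}[label={(A.\arabic*)}]
\item $x_i\sim\mathcal N(0,I_d)$ and $\varepsilon_i\sim\mathcal N(0,1)$, and the rows of $W^0$ and $W^*$ are uniform on the unit sphere. All of these are independent.
\item As $d\to\infty$, we have $k/d\to\gamma$, $k_*/d\to\gamma_*$ and $n/(kd)\to\alpha$, with limits in $(0,\infty)$. The step size $\eta$ and the number of steps $T$ are arbitrary constants.
\item $\sigma$ and $\sigma_*$ are $C^3$ with bounded second and third derivatives, and $\mu_0=\mu_1=\mu_0^*=\mu_1^*=0$.
\item $\psi$ is $C^1$ with bounded gradient.
\end{enumerate}

\begin{rem}
No convexity is assumed. For an even activation, the condition on $\mu_0,\mu_1$ only requires subtracting a constant. For any other activation it requires subtracting an affine function. Some such condition is natural here: if $\mu_1\ne0$, the population square loss has curvature of order $k$ in the directions that move all neurons together, which is far too large for a step size of order one.
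\end{rem}

The limit consists of a scalar process, which describes one training example, and a matrix process, which describes the weights. They interact only through deterministic coefficients. We treat $*$ as a time that precedes $0$.

The scalar process is $\m u^*=\m z^*$ and
\begin{equation}\label{eq:scalar}
\m u^t=\m z^t+\sum_{s=0}^{t-1}b_{ts}\m r^s,\qquad \m r^t=\psi(\m u^t,\m z^*,\varepsilon),\qquad
B_{ts}=\frac{\E[\m r^t\m r^s]}\alpha,\qquad c_{ts}=\E\frac{\partial\m r^t}{\partial\m z^s},
\end{equation}
where $(\m z^*,\m z^0,\m z^1,\dots)$ is centered Gaussian with covariance $K$ and is independent of $\varepsilon\sim\mathcal N(0,1)$.

The matrix process has four independent Gaussian inputs. The first two are $\m W^0\in\R^{k\times d}$ and $\m W^*\in\R^{k_*\times d}$, with i.i.d.\ $\mathcal N(0,1/d)$ entries. The third is a sequence of symmetric $d\times d$ matrices $\m G^t$. Its coordinates in a Frobenius-orthonormal basis are independent centered sequences with covariance $B_{ts}/d$. The fourth is a sequence of $k\times d$ matrices $\m Z^t$, whose entries are independent centered sequences with covariance $B_{ts}\xi'(q_{ts})/d$. For polynomials $\m P,\m P'$ in these matrices and their transposes, let $\ip{\m P,\m P'}=\lim_d k^{-1}\E\Tr(\m P^\top\m P')$. Define
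\begin{equation}\label{eq:matrix}
\begin{aligned}
\m S^t&=\mu_2(\m W^t)^\top\m W^t, &\m S^*&=\mu_2^*\sqrt{\gamma/\gamma_*}\,(\m W^*)^\top\m W^*,\\
\m M^t&=\m G^t+c_{t*}\m S^*+\sum_{s=0}^tc_{ts}\m S^s,\quad
&\m A^t&=\m Z^t+\sum_{s=0}^t\big[c_{ts}\xi'(q_{ts})+B_{ts}\xi''(q_{ts})R^W_{ts}\big]\m W^s,\\
\m E^t&=2\mu_2\m W^t\m M^t+\m A^t,
&\m D^t&=\m E^t-\ip{\m E^t,\m W^t}\m W^t,\qquad
\m W^{t+1}=\frac{\m W^t-\eta\m D^t}{\sqrt{1+\eta^2\ip{\m D^t,\m D^t}}}.
\end{aligned}
\end{equation}
The remaining coefficients are, for $t,s\ge0$,
\begin{equation}\label{eq:coef}
\begin{gathered}
q_{ts}=\ip{\m W^t,\m W^s},\quad K_{ts}=\ip{\m S^t,\m S^s}+\xi(q_{ts}),\quad K_{t*}=\ip{\m S^t,\m S^*},\quad K_{**}=\ip{\m S^*,\m S^*}+\xi_*(1),\\
R^W_{ts}=\lim_d\frac{\E\dv_{\m Z^s}\m W^t}{kd},\qquad R^S_{ts}=\lim_d\frac{\E\dv_{\m G^s}\m S^t}{kd},\qquad
b_{ts}=\frac{R^S_{ts}+\xi'(q_{ts})R^W_{ts}}\alpha .
\end{gathered}
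\end{equation}
A divergence is the trace of the Jacobian in the indicated matrix, with the other matrices and all coefficients held fixed. In particular, $R^W_{ts}=R^S_{ts}=0$ for $s\ge t$.

The recursion is explicit. The polynomials $\m W^0,\dots,\m W^t$ determine row $t$ of $q,K,R^W,R^S$ and $b$. These determine row $t$ of $B$ and $c$, and then $\m W^{t+1}$. Each limit is a finite sum given by Wick's formula. The three covariance matrices are positive semidefinite by the Schur product theorem.

\begin{thm}\label{thm:main}
Assume (A.1)--(A.4). Gradient descent can be coupled with the matrix process and with $n$ independent copies of the scalar process, the $i$th of which uses $\varepsilon_i$, so that for $t\in\{*,0,\dots,T\}$,
\[
\frac1k\norm{W^t-\m W^t}_F^2+\frac1n\sum_{i=1}^n(F^t_i-\m u^t_i)^2\longrightarrow0\quad\text{in probability.}
\]
\end{thm}

\begin{prop}\label{prop:errors}
If in addition $\chi$ is continuous with at most quadratic growth, then, in probability,
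\[
\mathcal E^t_{\rm train}\longrightarrow\E\chi(\m u^t,\m z^*,\varepsilon),\qquad
\mathcal E^t_{\rm gen}\longrightarrow\E\chi(\m z^t,\m z^*,\varepsilon).
\]
\end{prop}

\begin{rem}
The teacher's activation enters only through $\mu_2^*$ and $\xi_*(1)$. Its components of degree three and higher therefore act exactly like Gaussian noise added to $f^*$. The student's activation enters through the whole function $\xi$. Thus the rule of \cite{HuLu}, in which the higher components of $\sigma$ become independent noise, does not carry over to trained features. The student uses these components to memorize the training set.
\end{rem}

\begin{example}
Take $\ell=\frac12(u-y)^2$ and $\mu_2=0$. Then $K_{t*}=0$, and the test mean squared error equals $e_0=\xi(1)+\E y^2$ at every step. The first step gives $\m W^1=q(\m W^0-\eta\m Z^0)$ with $q=(1+\eta^2\xi'(1)e_0/\alpha)^{-1/2}$. Hence $b=b_{10}=-\eta q\xi'(q)/\alpha$, and the training mean squared error becomes $(1+b^2)e_0+2b(\xi(q)+\E y^2)$. For $\sigma\neq0$ and small $\eta>0$, this is less than $e_0$.
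\end{example}

The universality statement behind Theorem~\ref{thm:main} is not specific to gradient descent. Fix $L=(\log d)^C$, and let $\cW_L$ be the set of matrices with unit rows and spectral norm at most $L$. An \emph{admissible algorithm} first receives $F^*$. Then, for $t=0,\dots,T$, it chooses $W^t\in\cW_L$, receives $F(W^t)$, chooses $r^t\in[-L,L]^n$, and receives $D(W^t,r^t)$. Its choices are arbitrary measurable functions of the earlier answers and of an independent random seed.

Let $\tn u=\norm u_1$ for a forward answer and $\tn D=d\norm D_{\rm nuc}$ for a backward answer, where $\norm\cdot_{\rm nuc}$ is the nuclear norm. For a list of answers we add these norms, so that the typical size is $n$. Each answer is corrupted by independent additive noise $e$ with density proportional to $\exp(-\tn e/\delta_0)$, where $\delta_0=d^{-1/16}$. The list of noisy answers is the \emph{transcript}.

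\begin{thm}\label{thm:compare}
Assume (A.2), (A.3) and $x_i\overset{\rm i.i.d.}\sim\mathcal N(0,I_d)$. Fix a teacher with $\norm{W^*}\le L$, an admissible algorithm and its seed. Let $\pi$ and $\pi_G$ be the densities of the transcript under the true data and under the Gaussian model. Uniformly in these choices,
\[
\pi(a)\le\exp\big(n\,d^{-1/16}\polylog d\big)\,\pi_G(a)\qquad\text{whenever }\tn a\le n/\delta_0 .
\]
\end{thm}

The restriction on $a$ holds with probability tending to one, by Lemma~\ref{lem:uniform} and \eqref{eq:noise} below. Hence any property of the transcript that fails with probability $e^{-cn}$ in the Gaussian model holds with high probability for the true network.

\subsection{Related Work}

Gaussian equivalence for frozen features was established in \cite{Goldt,HuLu}. It was extended to non-convex risks in \cite{MS}, and, in a conditional form, to $n\asymp k\asymp d^2$ in \cite{Wen}. One gradient step on the features with $n\asymp k\asymp d$ is analyzed in \cite{Ba,Cui}. Mean-field equations for many steps have been proved for networks of bounded width with $n\asymp d$ \cite{CCM,Gerbelot}.

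In our regime, the Bayes-optimal error is known for quadratic activations \cite{Maillard,Xu} and has been studied by the replica method for general ones \cite{Barbier}. Those results do not concern gradient descent. The time scale on which neurons specialize at extensive width is investigated in \cite{ZBG}. The closest works are \cite{MBB}, on gradient flow for quadratic networks of extensive width, and \cite{MU}, where the width diverges after the dimension. Both replace the data by a Gaussian model and apply methods of statistical physics. Their settings differ from ours in several respects, including continuous time. To our knowledge, Theorem~\ref{thm:main} is the first rigorous exact limit for repeated gradient steps on the same data with $k\asymp d$ and $n\asymp kd$.

Universality theorems for iterative algorithms, such as \cite{BLM,DLS}, concern one fixed matrix with independent or semi-random entries. Here the matrix is the Jacobian of the network, which changes with the iterate. The idea of comparing path densities up to a factor $e^{o(n)}$ is due to Dembo, Lubetzky and Zeitouni \cite{DLZ}, who used it for spin glasses with independent couplings. Our comparison uses F\"ollmer's drift \cite{Lehec} and a martingale embedding in the manner of \cite{EMZ}. The Gaussian model is solved by the conditioning technique of \cite{Bolthausen,BM}. The term with $\xi''$ in \eqref{eq:matrix} is the Onsager correction of mixed spin glasses \cite{AMS}.

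\subsection{Paper Outline}

Section~\ref{sec:proof} derives Theorem~\ref{thm:main} and Proposition~\ref{prop:errors} from Theorem~\ref{thm:compare}. Section~\ref{sec:clt} proves Theorem~\ref{thm:compare}. Section~\ref{sec:end} discusses the assumptions. The a priori estimates are proved in the appendix.

\section{Proof of the Main Results}\label{sec:proof}

\emph{Notation}: We write $a\prec b$ if $a\le(\log d)^Cb$ for large $d$. Constants $C,c>0$ may depend on $T$ and on the model, and may change between occurrences. An event has \emph{overwhelming probability} if its complement has probability $O(d^{-A})$ for every $A$. The symb ol $\norm\cdot$ denotes the Euclidean or spectral norm, $\circ$ is the entrywise product, and $X$ has rows $x_i$.

To put all quantities on one scale, we set $|u|=\norm u$ for $u\in\R^n$, and $|V|=\sqrt d\,\norm V_F$ for $k\times d$, $k_*\times d$ and $d\times d$ matrices. Typical objects then have size $\sqrt n$. Adjoints, covariance operators and standard Gaussians on these spaces refer to $|\cdot|$. We have $\tn a\le C\sqrt n\,|a|$. Finally, we realize the initialization and the teacher as $W^0=\mathcal R(\m W^0)$ and $W^*=\mathcal R(\m W^*)$.

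\subsection{The Admissible Set of Weight Matrices}

Let $m_4(X)=\sup_{\norm v=1}\sum_i(v\cdot x_i)^4$.

\begin{lem}\label{lem:uniform}
Fix $L=(\log d)^C$. With overwhelming probability, $\max_i\norm{x_i}\le2\sqrt d$, $\norm X\prec\sqrt n$ and $m_4(X)\prec n$, and for all $W,W'\in\cW_L$ and $r\in\R^n$,
\[
\norm{\sigma'(XW^\top)}\prec\sqrt n,\qquad |D(W,r)|\prec|r|,\qquad |F(W)-F(W')|\prec|W-W'|,\qquad |F(W)|\prec\sqrt n .
\]
The same holds for the teacher's architecture. Moreover, $\E m_4(X)\prec n$.
\end{lem}

\begin{prop}\label{prop:apriori}
With overwhelming probability, the following holds for all $t\le T$. The quantities $\norm{W^t}$, $\norm{D^t}$, $\norm{F^t}_\infty$ and $\norm{F^*}_\infty$ are all $\prec1$, and $|D(W,r^t)-D^t|\prec|W-W^t|$ for every $W$ with unit rows.
\end{prop}

These two results are proved in Appendices~\ref{app:uniform} and~\ref{app:apriori}.

\subsection{A Perturbed Algorithm}

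We first replace gradient descent by an admissible algorithm that stays close to it. Let $L_0\ge(\log d)^2$ be a power of $\log d$ that exceeds the bounds in Proposition~\ref{prop:apriori}. Let $\clip$ be the Euclidean projection onto $\{\norm u_\infty\le L_0\}$ for vectors, and onto $\{\norm V\le L_0\}$ for matrices. For $y$ in the relevant set,
\begin{equation}\label{eq:clip}
|\clip(y+e'+e)-y|\le|e'|+(2L_0\tn e)^{1/2}.
\end{equation}
Indeed, $\clip$ is $1$-Lipschitz, and $y'=\clip(y+e)$ satisfies $|y'-y|^2\le\langle e,y'-y\rangle\le2L_0\tn e$.

For each noise $e$ in the transcript, $\tn e/\delta_0$ has a Gamma law whose shape parameter is the dimension of the answer. Therefore
\begin{equation}\label{eq:noise}
\PP(\tn e>C\delta_0n)\le e^{-n}.
\end{equation}

Put $\delta=\exp(-\sqrt{\log d})$. Then $\delta\polylog d\to0$, while $\delta^{-1}=d^{o(1)}$. The seed of the perturbed algorithm consists of $\m W^0$, of $\varepsilon$, and of independent standard Gaussians $N_u^t,N_M^t,N_A^t$ with the shapes of $F,M,A$. Write $a_F^t$ and $a_D^t$ for the noisy answers to its queries $\bar W^t$ and $(\bar W^t,\bar r^t)$. Starting from $\bar W^0=W^0$, it computes
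\begin{equation}\label{eq:perturbed}
\begin{aligned}
\bar u^t&=\clip(a_F^t+\delta N_u^t), &\bar r^t&=\psi(\bar u^t,\bar u^*,\varepsilon),\\
\bar D^t&=\clip\big(a_D^t+\delta P_{\bar W^t}(2\mu_2\bar W^tN_M^t+N_A^t)\big),\quad
&\bar W^{t+1}&=\mathcal R(\bar W^t-\eta P_{\bar W^t}\bar D^t).
\end{aligned}
\end{equation}
The first formula is also used for $t=*$.

The rows passed to $\mathcal R$ have length at least one, so $\norm{\bar W^{t+1}}\le\norm{\bar W^t}+|\eta| L_0(1+\norm{\bar W^t})$. Thus the algorithm is admissible, for a suitable $L=(\log d)^C$, whenever
\begin{equation}\label{eq:seed}
\max\{\norm{W^0},\norm{W^*},\norm\varepsilon_\infty\}\le\log d .
\end{equation}

With overwhelming probability,
\begin{equation}\label{eq:stable}
|\bar W^t-W^t|+|\bar u^t-F^t|+|\bar u^*-F^*|\prec\delta\sqrt n\qquad(0\le t\le T).
\end{equation}
This follows by induction. The bound on $\bar W^t-W^t$ gives the bounds on $\bar u^t-F^t$ and $\bar r^t-r^t$, by Lemma~\ref{lem:uniform}, \eqref{eq:clip} and \eqref{eq:noise}. Next,
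\[
D(\bar W^t,\bar r^t)-D^t=D(\bar W^t,\bar r^t-r^t)+\big[D(\bar W^t,r^t)-D^t\big]
\]
is controlled by Lemma~\ref{lem:uniform} and Proposition~\ref{prop:apriori}. By \eqref{eq:clip}, the same bound holds for $\bar D^t-D^t$. It passes to $\bar W^{t+1}-W^{t+1}$, because the rows of $D^t$ have length $\prec1$ and $\mathcal R$ is Lipschitz on rows of length at least one.

\subsection{Passing to the Gaussian Model}

Let $\QQ$ be the joint law of all variables when \eqref{eq:perturbed} is run in the Gaussian model. Define $M^t,A^t$ by \eqref{eq:MA} at $(\bar W^t,\bar r^t)$. List the quantities
\[
F^*+\delta N_u^*,\qquad F(\bar W^t)+\delta N_u^t,\qquad (M^t+\delta N_M^t,\ A^t+\delta N_A^t)
\]
in chronological order as $o_1,o_2,\dots$, and call the index of this list the \emph{stage}. Let $\mathcal F$ be generated by $\m W^0,\m W^*,\varepsilon$ and the noises $e$.

Given $\mathcal F$, each query is a function of the earlier $o_p$. Each $o_p$ is a linear image of the Gaussian data, determined by the query, plus $\delta$ times a new standard Gaussian. Let $\cK$ be the covariance operator of these linear images, computed with the queries held fixed. Sequential Gaussian conditioning gives
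\begin{equation}\label{eq:cond}
o_p=\cK_{p<}(\cK_{<<}+\delta^2)^{-1}o_<+\cS_p^{1/2}g_p,\qquad
\cS_p=\cK_{pp}+\delta^2-\cK_{p<}(\cK_{<<}+\delta^2)^{-1}\cK_{<p}.
\end{equation}
Here $<$ denotes the stages before $p$, and $\cS_p\succeq\delta^2$. Under $\QQ$, the $g_p$ are independent standard Gaussians, independent of $\mathcal F$.

Let $\mathcal A$ be the event that \eqref{eq:seed} holds and $\tn a\le n/\delta_0$. Under the true law, $\PP(\mathcal A)\to1$ by Lemma~\ref{lem:uniform} and \eqref{eq:noise}. On the probability space of the Gaussian model, define
\[
\frac{d\PP'}{d\QQ}=\frac{\mathbf 1_{\mathcal A}}{\PP(\mathcal A)}\,\frac{\pi(a)}{\pi_G(a)} .
\]
Under $\PP'$, the teacher, the seed and the transcript have their \emph{true} joint law conditioned on $\mathcal A$. The same is therefore true of the iterates \eqref{eq:perturbed}. The identity \eqref{eq:cond} still holds, by absolute continuity.

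By Theorem~\ref{thm:compare}, $d\PP'/d\QQ\le\exp(n\delta_0\polylog d)$. This has two consequences. First, by \eqref{eq:noise}, all the noises satisfy $\tn e\le C\delta_0n$ with $\PP'$-probability tending to one.

Second, the $g_p$ are still nearly Gaussian. By the chain rule, the relative entropies of the conditional laws of $g_p$ given $(\mathcal F,g_<)$, with respect to the standard Gaussian, have expected sum $\prec n\delta_0$. Apply Talagrand's inequality $W_2^2(\nu,\mathcal N(0,I))\le2\KL(\nu\|\mathcal N(0,I))$ \cite{Talagrand} at each stage. We obtain standard Gaussians $\tilde g_p$, each independent of $(\mathcal F,g_<,\tilde g_<)$, such that
\begin{equation}\label{eq:T2}
\sum_p\E'|g_p-\tilde g_p|^2\prec n\delta_0 .
\end{equation}

\subsection{Solving the Gaussian Model}\label{sec:solve}

In this subsection we work under $\PP'$. For vectors and matrices, $y\approx y'$ means that $|y-y'|\le\sqrt n\,d^{-c}$ with probability tending to one. For scalars it means $|y-y'|\le d^{-c}$. Factors $d^{o(1)}$, such as powers of $L$ and $\delta^{-1}$, do not affect this relation.

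We modify \eqref{eq:scalar}--\eqref{eq:coef} in two ways. We use $k/d$, $k_*/d$ and $n/(kd)$ as the values of $\gamma,\gamma_*,\alpha$. We also add $\delta^2I$ to the matrices $K$, $B$ and $B\circ\xi'(q)$ when generating $\m z,\m G,\m Z$, leaving the other formulas unchanged. By Lemma~\ref{lem:words} in Appendix~\ref{app:words}, the modified coefficients converge to the original ones.

From now on, $\m z^t,\m u^t,\m r^t\in\R^n$ collect $n$ copies of the scalar process. At a forward stage, put $\zeta_p=\m z^t$ and $\m o_p=\m u^t$. At a backward stage, put $\zeta_p=(\m G^t,\m Z^t)$ and $\m o_p=(\m M^t,\m A^t)$. The covariance operator of $\zeta$ is $\tilde\cK+\delta^2$, where
\[
\tilde\cK=(K\otimes I)\oplus(B\otimes I)\oplus\big((B\circ\xi'(q))\otimes I\big).
\]
We generate $\zeta$ from the Gaussians in \eqref{eq:T2} by
\begin{equation}\label{eq:zeta}
\zeta_p=\tilde\cK_{p<}\beta+\tilde\cS_p^{1/2}\tilde g_p,\qquad \beta=(\tilde\cK_{<<}+\delta^2)^{-1}\zeta_<,
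\end{equation}
where $\tilde\cS_p$ is the Schur complement in \eqref{eq:cond} for $\tilde\cK$. This gives the modified processes their intended law, up to $o(1)$ in total variation due to the conditioning on $\mathcal A$.

The next lemma shows that the memory terms $\m o-\zeta$ are produced by $\cK-\tilde\cK$.

\begin{lem}\label{lem:dual}
Suppose that $\bar W^t\approx\m W^t$ and $\bar r^t\approx\m r^t$ for all queries made up to stage $p$, and restrict the operators to these stages. Then, with probability tending to one, $\norm\cK\prec1$ and $\norm{\cK-\tilde\cK}_{\rm HS}\le\sqrt n\,d^{-c}$. Moreover,
\begin{equation}\label{eq:dual}
(\cK-\tilde\cK)_{p'<}\,\beta\approx\m o_{p'}-\zeta_{p'}\qquad\text{for every }p'\le p .
\end{equation}
\end{lem}

\begin{proof}
\emph{The operator $\cK$.} Let $\bar W^*=W^*$, and define $\bar S^t$ from $\bar W^t$ as in \eqref{eq:matrix}. Put
\[
Q^{ts}=\bar W^t(\bar W^s)^\top,\qquad \bar B_{ts}=\frac{\bar r^t\cdot\bar r^s}{\alpha n},\qquad
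\bar K_{ts}=\frac1k\Big[\Tr\bar S^t\bar S^s+\sum_{j,l}\xi(Q^{ts}_{jl})\Big].
\]
Differentiating the covariance of $U_i$ gives
\[
\E\,\nabla U_i(w)U_i(w')=\xi'(w\cdot w')w',\qquad
\E\,\nabla U_i(w)\nabla U_i(w')^\top=\xi'(w\cdot w')I+\xi''(w\cdot w')w'w^\top .
\]
Consider a vector with components $\lambda^s,\Lambda^s,V^s$ in the slots of $F,M,A$. Its image under $\cK$ has the following three components at time $t$:
\begin{align}
&\sum_s\bar K_{ts}\lambda^s+\frac1{\alpha k}\sum_s\Big[\Tr\bar S^t\Lambda^s+\sum_{j,l}\xi'(Q^{ts}_{jl})\big(\bar W^t(V^s)^\top\big)_{jl}\Big]\bar r^s,\label{eq:KF}\\
&\sum_s\frac{\bar r^t\cdot\lambda^s}n\bar S^s+\sum_s\bar B_{ts}\Lambda^s,\label{eq:KM}\\
&\sum_s\frac{\bar r^t\cdot\lambda^s}n\xi'(Q^{ts})\bar W^s+\sum_s\bar B_{ts}\Big[\xi'(Q^{ts})V^s+\big(\xi''(Q^{ts})\circ\bar W^t(V^s)^\top\big)\bar W^s\Big].\label{eq:KA}
\end{align}
If both indices are $*$, then $\xi$ stands for $(k/k_*)\xi_*$. If exactly one is $*$, it stands for $\sqrt{k/k_*}\sum_{m\ge3}\mu_m\mu_m^*q^m$, and all entries of $Q^{ts}$ count as off-diagonal. By (A.3), in each case $\xi,\xi',\xi''$ are Lipschitz on $[-1,1]$ and are bounded there by $C|q|^3$, $Cq^2$ and $C|q|$, respectively.

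The rows and columns of $Q=Q^{ts}$ have length at most $L$. Hence the absolute row and column sums of $\xi'(Q)$ are at most $CL^2$, and $\norm{\xi'(Q)}\prec1$. The diagonal blocks of $\cK$ are then $\prec1$ in norm. Since $\cK\succeq0$, so is $\cK$.

\emph{Off-diagonal entries.} The hypothesis gives $\norm{Q-\m W^t(\m W^s)^\top}_F^2\le kd^{-c}$. Using Lemma~\ref{lem:words}(c) and the boundedness of the entries, we get
\begin{equation}\label{eq:off}
\sum_{j\ne l}Q_{jl}^4+\sum_j(Q_{jj}-q_{ts})^2\le kd^{-c},\qquad \sum_{j,l}Q_{jl}^2\prec k ,
\end{equation}
with $q_{**}=1$. Cauchy--Schwarz bounds $\sum_{j\ne l}|Q_{jl}|^3$ by $kd^{-c}$. Therefore $\bar K_{ts}\approx K_{ts}$. The law of large numbers gives $\bar B_{ts}\approx B_{ts}$.

We can now bound the Hilbert--Schmidt norm. Each block linking a forward stage to a backward stage has rank at most one. The map $V\mapsto(\xi'(Q)-\xi'(q_{ts})I)V$ has squared Hilbert--Schmidt norm at most $kd\cdot d^{-c}$, by \eqref{eq:off}. For the map with $\xi''$ in \eqref{eq:KA}, this squared norm is $\sum_{j,l}\xi''(Q_{jl})^2\prec k$. The bound on $\cK-\tilde\cK$ follows.

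\emph{The memory terms.} Now let $(\lambda^s,\Lambda^s,V^s)$ be the components of $\beta$. They are linear combinations of the $\m z^s$, the $\m G^s$ and the $\m Z^s$, respectively, with coefficients at most $\delta^{-2}$. In particular $\norm{\Lambda^s}$ and $\norm{V^s}$ are at most $d^{o(1)}$.

If $\bar W^t$ or $\bar r^t$ has been queried by stage $p$, then $\m W^t$ or $\m r^t$ depends on $\zeta$ only through $\zeta_<$. Gaussian integration by parts therefore gives
\[
\E[\m r_i^t\lambda_i^s]=c_{ts},\qquad
\E\Tr(\m S^t\Lambda^s)=\frac{\E\dv_{\m G^s}\m S^t}d,\qquad
\E\Tr\big(\m W^t(V^s)^\top\big)=\frac{\E\dv_{\m Z^s}\m W^t}d .
\]
By concentration (Lemma~\ref{lem:words}) and the hypothesis,
\[
\frac{\bar r^t\cdot\lambda^s}n\approx c_{ts},\qquad \frac{\Tr\bar S^t\Lambda^s}k\approx R^S_{ts},\qquad
\frac1k\sum_j\Big[\big(\bar W^t(V^s)^\top\big)_{jj}-R^W_{ts}\Big]^2\approx0,
\]
and also $k^{-1}\Tr\bar S^*\Lambda^s\approx0$.

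The off-diagonal entries of $Q$ can be dropped from \eqref{eq:KF} and \eqref{eq:KA}. Indeed, the off-diagonal part of $\xi'(Q)$ has squared Frobenius norm at most $kd^{-c}$, and it is paired with matrices of spectral norm at most $d^{o(1)}$. For the term with $\xi''$, put $J=\bar W^t(V^s)^\top$ and use
\[
\sum_{j\ne l}Q_{jl}^2J_{jl}^2\le\Big(\sum_{j\ne l}Q_{jl}^4\Big)^{1/2}\big(k\norm J^4\big)^{1/2}\le kd^{-c}.
\]
Up to $\approx$, the three components are thus
\begin{gather*}
\sum_sK_{ts}\lambda^s+\sum_sb_{ts}\m r^s,\qquad
\sum_sB_{ts}\Lambda^s+\sum_sc_{ts}\m S^s,\\
\sum_sB_{ts}\xi'(q_{ts})V^s+\sum_{s\ne*}\big[c_{ts}\xi'(q_{ts})+B_{ts}\xi''(q_{ts})R^W_{ts}\big]\m W^s ,
\end{gather*}
where $b_{*s}=0$. In each expression the first sum is the component of $\tilde\cK\beta$. The second sums are $\m u^t-\m z^t$, $\m M^t-\m G^t$ and $\m A^t-\m Z^t$.
\end{proof}

We now prove by induction on $p$ that $o_p\approx\m o_p$, and that the hypothesis of Lemma~\ref{lem:dual} holds at the next stage. Initially, $W^*\approx\m W^*$ and $W^0\approx\m W^0$.

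Applying \eqref{eq:dual} with $p'<p$ gives $(\cK_{<<}+\delta^2)\beta\approx\m o_<\approx o_<$. Hence the first term in \eqref{eq:cond} is $\approx\cK_{p<}\beta$. On operators with spectrum in $[\delta^2,\polylog d]$, inverses and square roots are $d^{o(1)}$-Lipschitz in the Hilbert--Schmidt norm. Hence $\norm{\cS_p^{1/2}-\tilde\cS_p^{1/2}}_{\rm HS}\le\sqrt n\,d^{-c}$. Since $\tilde g_p$ is independent of $\cS_p$, \eqref{eq:T2} gives $\cS_p^{1/2}g_p\approx\tilde\cS_p^{1/2}\tilde g_p$. Applying \eqref{eq:dual} with $p'=p$, and then \eqref{eq:zeta}, we obtain
\[
o_p\approx\tilde\cK_{p<}\beta+(\m o_p-\zeta_p)+\tilde\cS_p^{1/2}\tilde g_p=\m o_p .
\]

It remains to check the next query. After a forward stage, $\bar u^t=\clip(o_p+e)$ and $\norm{\m u^t}_\infty\le L_0$. By \eqref{eq:clip}, $\bar u^t\approx\m u^t$, and so $\bar r^t\approx\m r^t$.

After a backward stage, the argument of $\clip$ in $\bar D^t$ is $e$ plus a matrix $\approx P_{\bar W^t}\m E^t$, by \eqref{eq:MA}. By Lemma~\ref{lem:words}, corresponding rows of $\m E^t$ and $\m W^t$ have inner product $\approx\ip{\m E^t,\m W^t}$. Hence $P_{\bar W^t}\m E^t\approx\m D^t$, and \eqref{eq:clip} gives $P_{\bar W^t}\bar D^t\approx\m D^t$. By the same lemma, the rows of $\m W^t-\eta\m D^t$ have squared length $\approx1+\eta^2\ip{\m D^t,\m D^t}$. Therefore $\bar W^{t+1}\approx\m W^{t+1}$, which closes the induction.

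\subsection{Proof of Theorem~\ref{thm:main}}

On $\mathcal A$, glue the true probability space to the one just constructed, along the teacher, the seed and the transcript. A modification on an event of probability $o(1)$ gives the modified processes exactly their intended law. By \eqref{eq:stable}, with probability tending to one,
\begin{equation}\label{eq:final}
|W^t-\m W^t|+|F^t-\m u^t|\prec\delta\sqrt n .
\end{equation}

To remove the modification, write each of $\m z,\m G,\m Z$ as the symmetric square root of its temporal covariance applied to independent standard Gaussians. Drive the original processes with the same Gaussians. The covariances and the coefficients converge, $\psi$ is Lipschitz, and all the matrices have spectral norm $O(1)$. The two versions therefore differ by $o(\sqrt n)$ in $|\cdot|$, in probability. \hfill$\square$

\subsection{Proof of Proposition~\ref{prop:errors}}

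By Theorem~\ref{thm:main}, the empirical law of $(F_i^t,F_i^*,\varepsilon_i)$ converges to the law of $(\m u^t,\m z^*,\varepsilon)$ in the $2$-Wasserstein distance. This gives the training error.

For the generalization error, condition on $W^t$ and $W^*$. The covariance of $(f_{W^t}(x),f^*(x))$ is given by the formula for $\bar K$ in Lemma~\ref{lem:dual}, with $W^t$ in place of $\bar W^t$. By \eqref{eq:final} and Proposition~\ref{prop:apriori}, \eqref{eq:off} holds for these matrices with $\delta^2\polylog d$ in place of $d^{-c}$. The covariance therefore converges to that of $(\m z^t,\m z^*)$.

The second-order Poincar\'e inequality \cite[Theorem 2.2]{Chatterjee} bounds the total variation distance between $g(x)$ and a Gaussian with the same mean and variance by
\[
2\sqrt5\,(\E\norm{\nabla g}^4)^{1/4}(\E\norm{\nabla^2g}^4)^{1/4}/\operatorname{Var}g .
\]
We have $\nabla f_W=k^{-1/2}W^\top\sigma'(Wx)$ and $\nabla^2f_W=k^{-1/2}W^\top\diag(\sigma''(Wx))W$. So for any fixed linear combination $g$ of $f_{W^t}$ and $f^*$, the numerator is $\prec d^{-1/2}$. Combinations whose variance tends to zero need no argument. Thus the pair converges in law, together with its second moments, and the claim follows. \hfill$\square$

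\section{A Central Limit Theorem under Changes of Measure}\label{sec:clt}

Fix \emph{deterministic} queries $W^t\in\cW_L$ and $r^t\in[-L,L]^n$ for $0\le t\le T$. Let $Y(X)$ be the list of their noiseless answers, including $F^*$. It lies in a space of dimension $m=O(n)$. Under the standard Gaussian law $\nu_0$ of $X$, it has mean zero. Its counterpart $Y_G$ in the Gaussian model is the centered Gaussian vector with the same covariance.

\begin{prop}\label{prop:clt}
Let $\nu$ be any law with $h=\KL(\nu\|\nu_0)<\infty$. Then $X\sim\nu$ can be coupled with a random vector $Y'$ such that
\[
\KL\big(\mathrm{Law}(Y')\,\|\,\mathrm{Law}(Y_G)\big)\le h,\qquad \E\tn{Y(X)-Y'}\prec(n+h)\,d^{-1/4}.
\]
\end{prop}

The choice of norm matters here. The dual unit ball $\cC$ of $\tn\cdot$ consists of the lists $\beta=(\lambda^t,V^t)$ with $\norm{\lambda^t}_\infty\le1$ and $\norm{V^t}\le1$. Only such spread-out directions are tested.

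\subsection{A Martingale Representation}

We use two facts about entropy on Wiener space \cite{Lehec}. First, there are a Brownian motion $\mathcal B_\tau$ in $\R^{n\times d}$ and an adapted drift $v_\tau$ such that $X_\tau=\mathcal B_\tau+\int_0^\tau v$ satisfies
\[
X_1\sim\nu,\qquad \tfrac12\E\int_0^1\norm{v_\tau}_F^2\,d\tau=h .
\]
Second, a Brownian motion plus any adapted drift has relative entropy, with respect to Wiener measure, at most half the expected integral of the squared drift.

Let $H_\tau(X)$ be the Jacobian of $X\mapsto\E Y(X+\mathcal B_{1-\tau})$. It\^o's formula gives
\begin{equation}\label{eq:ito}
Y(X_1)=\int_0^1H_\tau(X_\tau)\,(d\mathcal B_\tau+v_\tau d\tau).
\end{equation}
Put $\Gamma_\tau=H_\tau(\mathcal B_\tau)H_\tau(\mathcal B_\tau)^*$ and $\bar\Gamma_\tau=\E\Gamma_\tau$. The case $v=0$ shows that $Y_G$ has covariance $\int_0^1\bar\Gamma_\tau d\tau$.

\begin{lem}\label{lem:bracket}
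Let $\Delta_\tau=\sup_{\beta\in\cC}\big(\norm{H_\tau(X_\tau)^*\beta}_F-|\bar\Gamma_\tau^{1/2}\beta|\big)\ge0$. Uniformly in $\tau$,
\[
\E\Delta_\tau^2+\E\norm{H_\tau(X_\tau)-H_\tau(\mathcal B_\tau)}_{\rm HS}^2+\E\norm{\Gamma_\tau^{1/2}-\bar\Gamma_\tau^{1/2}}_{\rm HS}^2\prec(n+h)\,d^{-1/2}.
\]
\end{lem}

\begin{proof}
Let $\sigma_\tau(u)=\E\sigma(u+\sqrt{1-\tau}\,z)$ with $z\sim\mathcal N(0,1)$. Orthogonal components of a standard Gaussian vector are independent. Hence smoothing $Y$ simply replaces $\sigma$ by $\sigma_\tau$ in \eqref{eq:passes}. The $i$th row of $H_\tau(X)^*\beta$ is therefore
\begin{equation}\label{eq:H}
\sum_t\frac{\lambda_i^t}{\sqrt k}(W^t)^\top\sigma_\tau'(W^tx_i)
+\frac{kd}n\sum_t\frac{r_i^t}{\sqrt k}\Big[(\hat V^t)^\top\sigma'_\tau(W^tx_i)+(W^t)^\top\big(\sigma''_\tau(W^tx_i)\circ\hat V^tx_i\big)\Big].
\end{equation}
The first sum includes the analogous term for the teacher, and $\hat V^t=P_{W^t}V^t$. For $\beta\in\cC$, the matrix $\hat V^t$ has rows of length at most one and $\norm{\hat V^t}\le1+L$.

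\emph{The first two terms.} Let $J_\beta(X)$ be obtained from \eqref{eq:H} by truncating the entries of $\hat V^tx_i$ to $[-d^{1/4},d^{1/4}]$. Since $\sigma''$ and $\sigma'''$ are bounded, $J_\beta$ has Lipschitz constant $\prec d^{-1/4}$ in the Frobenius norm. The part of a number $u$ removed by the truncation is $1$-Lipschitz in $u$ and is at most $u^2d^{-1/4}$ in absolute value. Consequently, for any $X$,
\[
\sup_{\beta\in\cC}\norm{H_\tau(X)^*\beta-J_\beta(X)}_F\prec d^{-1/4}\big(m_4(\mathcal B_\tau)^{1/2}+\norm{X-\mathcal B_\tau}_F\big).
\]
We have $\E m_4(\mathcal B_\tau)\prec n$ and $\E\norm{X_\tau-\mathcal B_\tau}_F^2\le2h$. It follows that
\begin{equation}\label{eq:Hdiff}
\E\sup_{\beta\in\cC}\norm{(H_\tau(X_\tau)-H_\tau(\mathcal B_\tau))^*\beta}_F^2\prec(n+h)\,d^{-1/2}.
\end{equation}
A standard Gaussian $\beta$ has expected squared dual norm $O(\log d)$. Averaging over an independent such $\beta$ turns \eqref{eq:Hdiff} into the second bound of the lemma.

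The set $\cC$ has a net of mesh $d^{-C}$ and size $e^{O(n\log d)}$. Gaussian concentration and a union bound give
\[
\E\sup_{\beta\in\cC}\big(\norm{J_\beta(\mathcal B_\tau)}_F-\E\norm{J_\beta(\mathcal B_\tau)}_F\big)^2\prec nd^{-1/2}.
\]
Also, $\E\norm{H_\tau(\mathcal B_\tau)^*\beta}_F\le|\bar\Gamma_\tau^{1/2}\beta|$. Together with the truncation estimate and \eqref{eq:Hdiff}, this bounds $\E\Delta_\tau^2$.

\emph{The third term.} Write $\Gamma_\tau=\sum_iH_iH_i^*$, where $H_i$ is the Jacobian in the $i$th row of $\mathcal B_\tau$. The summands are independent. Split $H_i$ into its forward part $H_i^F$ and its backward part $H_i^D$.

By \eqref{eq:H}, the following bounds hold in every fixed moment. The part $H_i^F$ has at most $T+2$ nonzero rows, each of length $\prec1$. The part $H_i^D$ has operator norm $\prec d^{-1/2}$, because $|V|=1$ means $\norm V_F=d^{-1/2}$. As it has $d$ columns, its Hilbert--Schmidt norm is $\prec1$. Thus every block of $H_iH_i^*$ that involves $H_i^D$ has Hilbert--Schmidt norm $\prec d^{-1/2}$.

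The remaining entries are inner products of two rows of $H_i^F$. These rows have Lipschitz constant $\prec d^{-1/2}$, so the entries have variance $\prec1/d$ by the Poincar\'e inequality. Therefore $\E\norm{\Gamma_\tau-\bar\Gamma_\tau}_{\rm HS}^2\prec n/d$. The Powers--St{\o}rmer inequality \cite{PS} gives
\[
\norm{\Gamma_\tau^{1/2}-\bar\Gamma_\tau^{1/2}}_{\rm HS}^2\le\norm{\Gamma_\tau-\bar\Gamma_\tau}_{\rm nuc}\le\sqrt m\,\norm{\Gamma_\tau-\bar\Gamma_\tau}_{\rm HS},
\]
which completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:clt}}

For large $d$ we have $m\le nd$. The polar decomposition then gives $H_\tau(\mathcal B_\tau)=\Gamma_\tau^{1/2}O_\tau$ with $O_\tau O_\tau^*=I$. By L\'evy's theorem, $\mathcal B'=\int O_\tau d\mathcal B_\tau$ is a Brownian motion. By the minimax theorem,
\[
\min_{|v'|\le\norm{v_\tau}_F}\tn{H_\tau(X_\tau)v_\tau-\bar\Gamma_\tau^{1/2}v'}
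=\max_{\beta\in\cC}\Big[\langle\beta,H_\tau(X_\tau)v_\tau\rangle-\norm{v_\tau}_F\,|\bar\Gamma_\tau^{1/2}\beta|\Big]\le\Delta_\tau\norm{v_\tau}_F .
\]
Choose $O_\tau$ and a minimizer $v'_\tau$ measurably, and set
\[
Y'=\int_0^1\bar\Gamma_\tau^{1/2}(d\mathcal B'_\tau+v'_\tau d\tau).
\]
Without the drift, this integral has the law of $Y_G$. The drift $v'$ is no larger than $v$, so the entropy bound follows by data processing.

By \eqref{eq:ito}, the difference $Y(X_1)-Y'$ equals
\[
\int_0^1\big(H_\tau(X_\tau)-H_\tau(\mathcal B_\tau)\big)d\mathcal B_\tau+\int_0^1\big(\Gamma_\tau^{1/2}-\bar\Gamma_\tau^{1/2}\big)d\mathcal B'_\tau+\int_0^1\big(H_\tau(X_\tau)v_\tau-\bar\Gamma_\tau^{1/2}v_\tau'\big)d\tau .
\]
For the first two integrals, use $\tn\cdot\le C\sqrt n\,|\cdot|$ and It\^o's isometry. The third has expected $\tn\cdot$-norm at most $(2h\int_0^1\E\Delta_\tau^2d\tau)^{1/2}$. Lemma~\ref{lem:bracket} bounds all three as required. \hfill$\square$

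\subsection{Proof of Theorem~\ref{thm:compare}}

A value $a$ of the transcript determines all the queries. Let $Y$ and $Y_G$ correspond to these queries. Given the data, the density of the transcript at $a$ is the product of the noise densities. Therefore, with $\Psi(y)=\tn{a-y}/\delta_0$,
\[
\frac{\pi(a)}{\pi_G(a)}=\frac{\E e^{-\Psi(Y(X))}}{\E e^{-\Psi(Y_G)}} .
\]
Adaptivity no longer appears in this formula.

Let $\nu$ have density proportional to $e^{-\Psi(Y)}$ with respect to $\nu_0$. Then
\[
h+\E_\nu\Psi(Y)=-\log\E_{\nu_0}e^{-\Psi(Y)}\le\E_{\nu_0}\Psi(Y).
\]
The bounds on $H_i$ in Lemma~\ref{lem:bracket} give $\E_{\nu_0}|Y|^2\prec n$. Since $\tn a\le n/\delta_0$, it follows that $h\le Cn/\delta_0^2$. The Gibbs variational principle and Proposition~\ref{prop:clt} now give
\[
-\log\E e^{-\Psi(Y_G)}\le h+\E\Psi(Y')\le h+\E_\nu\Psi(Y)+nd^{-1/4}\delta_0^{-3}\polylog d .
\]
Since $d^{-1/4}\delta_0^{-3}=d^{-1/16}$, this proves the theorem. \hfill$\square$

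\section{Conclusion and Final Remarks}\label{sec:end}

We have shown that Gaussian equivalence persists when the features of a wide two-layer network are trained on a sample whose size is comparable to the number of weights, and we have computed the resulting learning curves. Three restrictions remain.

\emph{Long times.} The number of steps is fixed as $d\to\infty$. Our stability estimates lose logarithmic factors at each step, so they do not justify exchanging this limit with $T\to\infty$ or with the passage to gradient flow. On our time scale the neurons do not specialize. Indeed, Theorem~\ref{thm:main} and Lemma~\ref{lem:words}(c) give $k^{-1}\sum_j\max_l(w_j^t\cdot w_l^*)^2\to0$.

\emph{Affine components.} When $\mu_1\ne0$, we expect the linear part of the network to relax on a much shorter time scale than the rest. We have not analyzed this case.

\emph{Other training rules.} Theorem~\ref{thm:compare} already allows momentum, mini-batches and discontinuous updates, provided that the queries are admissible. Removing the noise for such rules requires an analogue of Proposition~\ref{prop:apriori}. Trained output weights and non-smooth activations are not covered.

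\appendices

\section{Uniform Bounds for the Forward and Backward Passes}\label{app:uniform}

We prove Lemma~\ref{lem:uniform}. Work on the event $\max_i\norm{x_i}\le2\sqrt d$. There, the functions below are H\"older continuous in their parameters, with constants polynomial in $d$. A supremum over $N$ bounded real parameters thus reduces to a net of size $e^{O(N\log d)}$.

\emph{Elementary bounds.} For $I\subset\{1,\dots,n\}$, let $X_I$ be the corresponding rows of $X$. The Gaussian singular value bound and a union bound give $\norm{X_I}^2\prec|I|+d$ for all $I$. The $s$th largest of the numbers $(v\cdot x_i)^2$ is therefore $\prec1+d/s$, and $m_4(X)\prec n+d^2\prec n$. The bound on $\E m_4(X)$ follows because $m_4(X)\le\norm X_F^4$.

Put $g(x)=\sigma'(Wx)$. This map is $CL$-Lipschitz, and it has mean zero because $\mu_1=0$. For unit vectors $r$ and $v$, the function $r^\top\sigma'(XW^\top)v$ of $X$ is centered and $CL$-Lipschitz. A union bound over $(r,v,W)$ gives $\norm{\sigma'(XW^\top)}\prec\sqrt n$.

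\emph{The Jacobian.} Let $V=P_WV$ with $\norm V_F\le1$. Put $\phi_V(x)=g(x)^\top Vx$, which has mean zero. We claim that, uniformly in $W,V,I$ and signs $\epsilon_i$,
\begin{equation}\label{eq:subset}
\sum_{i\in I}\epsilon_i\phi_V(x_i)\prec\sqrt{ns},\qquad s=|I| .
\end{equation}
If $s\le d$, the sum is at most $\max_i\norm{g(x_i)}\sqrt s\,\norm{X_I}\prec d\sqrt s$, which suffices.

Let $s>d$. Group the singular values of $V$ into dyadic blocks of indices. This writes $V$ as a sum of $O(\log d)$ matrices, each of rank at most some $\rho\le d$ and of spectral norm at most $\rho^{-1/2}$. It is enough to bound the centered sum for one such matrix, which we again call $V$. Let the columns of $U$ be its right singular vectors, and put
\[
\bar g(x)=\E[g(x)\mid U^\top x],\qquad \bar\phi(x)=\bar g(x)^\top Vx .
\]

Given $XU$, the sum $\sum_I\epsilon_i(\phi_V-\bar\phi)(x_i)$ is centered. It is $CL\norm{X_IV^\top}_F$-Lipschitz in the remaining coordinates of $X$. A union bound over $e^{O(n\log d)}$ choices shows that it is $\prec\sqrt n\,\norm{X_I}\prec\sqrt{ns}$.

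The other sum, $\Sigma=\sum_I\epsilon_i(\bar\phi(x_i)-\E\bar\phi)$, has fewer parameters. Since $W$ has unit rows, $\bar\phi$ depends only on $(U,VU,WU)$. Including $I$ and the signs, there are $e^{O((\rho d+s)\log d)}$ choices.

We have $\norm{\nabla\bar\phi}\le\norm{V^\top\bar g}+CL\norm{Vx}$. The function $(\sum_I\norm{V^\top\bar g(x_i)}^2)^{1/2}$ is $CL\rho^{-1/2}$-Lipschitz, and its second moment is at most $CL^2s$ by the Poincar\'e inequality. The same is true of $L\norm{X_IV^\top}_F$. The Gaussian inequality $\norm\Sigma_{L^p}\le C\sqrt p\,\norm{\nabla\Sigma}_{L^p}$ for centered $\Sigma$ \cite{Pisier} then gives
\[
\norm\Sigma_{L^p}\le CL\big(\sqrt{ps}+p/\sqrt\rho\big),\qquad p\ge2 .
\]
Take $p=(\rho d+s)\log^2d$. Markov's inequality and the union bound give
\[
\Sigma\prec\sqrt{(\rho d+s)s}+d\sqrt\rho+s\le C\sqrt{ns},
\]
where we used $\rho\le d<s\le n$. This proves \eqref{eq:subset}.

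By \eqref{eq:subset}, the $s$th largest value of $|\phi_V(x_i)|$ is $\prec\sqrt{n/s}$. Hence $\sum_i\phi_V(x_i)^2\prec n$. Since $\Tr(V^\top D(W,r))=\frac{\sqrt k}n\sum_ir_i\phi_V(x_i)$, we obtain $|D(W,r)|\prec|r|$.

\emph{The forward pass.} The derivative of $F$ in a tangent direction $V$ is $k^{-1/2}(\phi_V(x_i))_i$, which has norm $\prec|V|$. We apply this bound on $\cW_{CL}$. It then suffices to join $W$ to $W'$ inside that set by a path of length $O(|W-W'|)$.

Choose a matrix with unit rows and spectral norm $O(1)$, whose $j$th row has inner product at least $-1/2$ with both $w_j$ and $w_j'$. A random choice works. Let $W''$ use these rows when $w_j\cdot w_j'<0$, and the rows of $W$ otherwise. On the segments from $W$ to $W''$ and from $W''$ to $W'$, all rows have length at least $1/2$. Normalizing the rows gives the required path.

Finally, $|F(W)|\prec\sqrt n$ for one fixed $W$ by the same moment inequality. It then holds for all $W$, since $\cW_L$ has diameter $O(\sqrt n)$. \hfill$\square$

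\section{Boundedness of the Iterates}\label{app:apriori}

We prove Proposition~\ref{prop:apriori}. Let $\omega$ be the standard Gaussian vector $(X,\varepsilon,\sqrt d\,\m W^0,\sqrt d\,\m W^*)$. Call a quantity \emph{regular} if, on some event of overwhelming probability, it is a Lipschitz function of $\omega$ with respect to $|\cdot|$, with constant $\prec1$.

If a scalar $\varphi$ is $\kappa$-Lipschitz on an event $\Omega$ of probability at least $0.9$, then
\begin{equation}\label{eq:conc}
\PP\big(\Omega\cap\{|\varphi-\operatorname{med}\varphi|>\kappa(C+s)\}\big)\le2e^{-s^2/2}.
\end{equation}
To see this, extend $\varphi|_\Omega$ to a $\kappa$-Lipschitz function and apply Gaussian concentration. The medians of $\varphi$ and of the extension differ by $O(\kappa)$.

We show by induction that $W^t$ is regular and that $\norm{W^t}\prec1$. Both statements are clear for $W^0$ and $W^*$. At each step we intersect with the event of Lemma~\ref{lem:uniform}, for a large enough $L$.

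\emph{Outputs.} On the ball of radius $2\sqrt d$ we have $\norm{\nabla_xf_W}\prec1$. With Lemma~\ref{lem:uniform}, this shows that $F^t$, $F^*$ and $r^t$ are regular and have norm $\prec\sqrt n$. Their coordinates are exchangeable, so each coordinate has median $\prec1$ in absolute value. By \eqref{eq:conc}, their sup norms are $\prec1$.

\emph{Curvature.} The $j$th row of $D(W,r^t)$ is the spherical gradient at $w_j$ of
\[
\mathcal H(w)=\frac{\sqrt k}n\sum_ir_i^t\sigma(w\cdot x_i).
\]
For orthonormal $w,v$, the second derivative of $\mathcal H$ along the great circle through $w$ in direction $v$ is
\[
\varphi_{w,v}=\frac{\sqrt k}n\sum_ir_i^t\big[\sigma''(w\cdot x_i)(v\cdot x_i)^2-\sigma'(w\cdot x_i)(w\cdot x_i)\big].
\]
The bracket and its gradient in $x_i$ are at most $C(1+(v\cdot x_i)^2+(w\cdot x_i)^2)$ in size. By Cauchy--Schwarz and $m_4(X)\prec n$, the Lipschitz constant of $\varphi_{w,v}$ is $\prec\sqrt{k/n}\asymp d^{-1/2}$. This holds on an event that does not depend on $(w,v)$.

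Rotating the inputs, the initialization and the teacher together preserves their law and leaves $r^t$ unchanged. Hence all the $\varphi_{w,v}$ have a common median $\varphi_0$. By \eqref{eq:conc} and a net of size $e^{O(d\log d)}$, we get $\sup_{w,v}|\varphi_{w,v}-\varphi_0|\prec1$. A second derivative averages to zero around a circle, so $|\varphi_0|\prec1$ as well.

The spherical Hessian of $\mathcal H$ is thus $\prec1$ everywhere. So is its spherical gradient, since the first derivative vanishes somewhere on each great circle. The gradient is therefore Lipschitz on the sphere with constant $\prec1$. This is the last assertion of the proposition.

\emph{The update.} We now know that $D(W,r)$ is Lipschitz in $W$ at $r=r^t$. By Lemma~\ref{lem:uniform}, it is Lipschitz in $r$ at every admissible $W$. Replacing $X$ by $X'$ changes it, in $|\cdot|$, by at most
\[
\frac{\sqrt{kd}}n\,\norm r_\infty\big(C\norm W\norm X+\norm{\sigma'(X'W^\top)}\big)\norm{X-X'}_F\prec\norm{X-X'}_F .
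\]
Changing $W$, $r$ and $X$ in this order shows that $D^t$ is regular.

For unit vectors $u,v$, the scalar $u^\top D^tv$ then has Lipschitz constant $\prec d^{-1/2}$. Its law is symmetric, by the orthogonal transformation $-I_d$. Applying \eqref{eq:conc} on a net of size $e^{O(d)}$ gives $\norm{D^t}\prec1$. Finally, the rows of $W^t-\eta D^t$ have length at least one. Hence $W^{t+1}$ is regular and $\norm{W^{t+1}}\prec1$. \hfill$\square$

\section{Polynomials in Gaussian Matrices}\label{app:words}

\begin{lem}\label{lem:words}
Consider finitely many polynomials of bounded degree in $\m W^0,\m W^*,\m G^s,\m Z^s$ and their transposes, with bounded coefficients and bounded temporal covariances. Evaluate all limits at $\gamma=k/d$ and $\gamma_*=k_*/d$. The following statements hold with probability tending to one.
\begin{enumerate}[label=(\alph*)]
\item All spectral norms are $O(1)$.
\item $|k^{-1}\Tr(\m P^\top\m P')-\ip{\m P,\m P'}|\prec d^{-1/2}$. The expectations in \eqref{eq:coef} are within $O(1/d)$ of their limits.
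\item If $\m P$ and $\m P'$ are $k\times d$, all entries of $\m P(\m P')^\top-\ip{\m P,\m P'}I$ and of $\m P(\m W^*)^\top$ are $\prec d^{-1/2}$ in absolute value. So are those of $\m W^*(\m W^*)^\top-I$.
\end{enumerate}
Moreover, the coefficients of the modified recursion in Section~\ref{sec:solve} converge to those of \eqref{eq:scalar}--\eqref{eq:coef}.
\end{lem}

\begin{proof}
Part (a) follows from the norm bound for a single Gaussian matrix.

By the genus expansion in Wick's formula \cite{MingoSpeicher}, the expectation of $d^{-1}$ times the trace of a word is a polynomial in the covariances and in $k/d$, $k_*/d$ and $1/d$. Its variance is $O(d^{-2})$ by the Poincar\'e inequality. The divergence of a word is a finite sum of products of two traces, plus single traces of size $O(d)$. This gives (b).

For (c), multiply $\m W^0$ and all the $\m Z^s$ on the left by an independent Haar orthogonal matrix $O$. This preserves their joint law and maps each $k\times d$ polynomial $\m P$ to $O\m P$. The claim then follows from (a), (b) and concentration on the sphere. The statement for $\m W^*$ is proved in the same way.

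Finally, the limits in (b) are continuous in the coefficients, the covariances and $\gamma,\gamma_*$. The expectations defining $B$ and $c$ are continuous in $b$, $\alpha$ and the covariance of $\m z$, by (A.4) and dominated convergence. The recursion never inverts a covariance matrix. Induction on $t$ therefore gives the convergence as $\delta\to0$ and the ratios converge.
\end{proof}

\end{document}
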